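# Adjoint Selmer groups and monodromy of irreducible automorphic Galois representations over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be the $p$-adic Galois representation attached to a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_n$ over a CM or totally real field $F$. We prove that $H^1_f(F,\operatorname{ad}\rho)=0$ whenever $\rho$ is irreducible over $F(\zeta_{p^\infty})$. There is no self-duality, residual or local hypothesis. We also prove that an irreducible $\rho$ satisfies full local–global compatibility, including the monodromy operator, at every place not dividing $p$. For $n=2$ the latter result is unconditional.

## 1. Introduction

Let $F$ be a CM or totally real field and $\pi$ a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$. Fix $\iota:\overline{\mathbb Q}_p\cong\mathbb C$, and put $\rho=r_\iota(\pi)$ and $F_\infty=F(\zeta_{p^\infty})$. The Bloch–Kato conjecture predicts that $H^1_f(F,\operatorname{ad}\rho)=0$. Local–global compatibility predicts that
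$$\mathrm{WD}(\rho|_{G_{F_v}})^{F\text{-ss}}\cong \mathrm{rec}^T(\pi_v).\tag{LG$_v$}$$
We say that $\rho$ is *generic* at $v$ if $W=\mathrm{WD}(\rho|_{G_{F_v}})$ satisfies $\operatorname{Hom}(W,W(1))=0$. This is equivalent to (LG$_v$); see §2.1.

### Previous results

A'Campo [A] proved that the larger group $H^1_g(G_{F,S},\operatorname{ad}\rho)$ vanishes. He assumed that $p\nmid 2n$, that $\bar\rho$ is decomposed generic with enormous image over $F(\zeta_p)\ne F$, and that $\rho$ is generic at the ramified places.

The best result I know of is due to A'Campo, Hevesi, Thorne and Whitmore [AHTW2]. They remove the residual hypotheses and prove that $H^1_f(F,\operatorname{ad}\rho)=0$ under the following assumptions.

1. The group $\rho(G_{F_\infty})$ is enormous.
2. The representation $\rho$ is pure at every finite place. More generally, genericity conditions at all finite places suffice, together with $H^1(L/F,\operatorname{ad}\rho(1))=0$ for the extension $L/F_\infty$ cut out by $\operatorname{ad}\rho$.

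For polarizable $\pi$, Thorne [Tho], building on [All, NT], needs only irreducibility over $F_\infty$. He treats only the conjugate self-dual part of the Selmer group.

Genericity is known for polarizable $\pi$ [Car]. For other $\pi$, (LG$_v$) is known up to semisimplification [Var, AHTW1]. The monodromy operator has been determined in special cases by potential automorphy. Allen and Newton [AN] treat $n=2$, weight zero and a density-one set of $p$; further cases are in [Mat].

### New results

**Theorem A.** *Let $p$ be any prime. If $\rho|_{G_{F_\infty}}$ is irreducible, then $H^1_f(F,\operatorname{ad}\rho)=0$.*

*If moreover $\rho$ is generic at the places above $p$ (for example, if $\pi$ is unramified there), then $H^1_g(G_{F,S},\operatorname{ad}\rho)=0$ for every finite set $S$ containing the $p$-adic and ramified places.*

**Theorem B.** *If $\rho$ is irreducible, then* (LG$_v$) *holds at every finite place $v\nmid p$.*

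**Corollary C.** *Suppose that $n=2$, or that $n=3$ and $F$ is totally real. Then* (LG$_v$) *holds for all $\pi$, all $p$ and all $v\nmid p$. Moreover $H^1_f(F,\operatorname{ad}\rho)=0$, provided $\pi\not\cong\pi\otimes\chi$ for every nontrivial finite order character $\chi$ of $\operatorname{Gal}(F_\infty/F)$.*

Theorem A weakens assumption 1 to irreducibility and removes assumption 2. Restriction to a finite extension is injective on $H^1$, so it also applies to representations that become automorphic over $F$. It therefore contains the vanishing theorems of [A] and [AHTW2].

I do not prove irreducibility in general, nor (LG$_v$) for $v\mid p$. Like [AHTW2], this paper depends on the recent preprints [AHTW1] and [Hev].

### The idea

Multiplicity one makes the top patched cohomology group *cyclic* over the ring of diamond operators, with at most $l_0=n[F^+:\mathbb Q]-1$ relations. Hence the branches of the local deformation spaces in its support have embedding codimension at most $l_0$.

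We apply this to $\rho\otimes\operatorname{Ind}\psi$, chosen so that each relevant Weil–Deligne representation $W$ is replaced by $W^{\oplus d}$. Then $l_0$ grows linearly in $d$. A branch that could obstruct either theorem has embedding codimension growing quadratically in $d$, so it is excluded for large $d$.

The patching uses ideas of Calegari–Geraghty, Kisin and Scholze, and of [Pan, NT, AHTW2]. Taylor–Wiles places with repeated Frobenius eigenvalues are due to Thorne; see [Tho]. Tensoring with an induced character is a device of M. Harris, used here for a different purpose.

## 2. Results used

### 2.1. Characteristic zero

By [HLTT, Sch, Var] and [AHTW1, Theorem 1.2.1], $r_\iota(\pi)$ is de Rham with the Hodge–Tate weights predicted by $\pi_\infty$. These are distinct at each embedding. The same results give (LG$_v$) after semisimplification at every finite $v$.

We also use the following standard facts (cf. [All, §§1.1–1.2]).

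- Genericity is unchanged by Frobenius semisimplification.
- An irreducible representation of $\mathrm{GL}_n(F_v)$ is generic if and only if its parameter is. In particular $\mathrm{rec}^T(\pi_v)$ is generic.
- A generic Frobenius-semisimple parameter is determined by its semisimplification, because its monodromy lies in the open orbit.
- If $\rho$ is generic at $v$, then $H^1_f(F_v,\operatorname{ad}\rho)=H^1_g(F_v,\operatorname{ad}\rho)$. For $v\nmid p$ this is all of $H^1$.

Thus (LG$_v$) is equivalent to genericity at $v$. Both hold when $\mathrm{rec}^T(\pi_v)$ has zero monodromy.

### 2.2. Torsion classes

Let $F$ be imaginary CM and put $f=[F^+:\mathbb Q]$. Let $\Pi$ be regular algebraic cuspidal on $\mathrm{GL}_m(\mathbb A_F)$. Let $S=S_0\sqcup S_1$ be a finite, conjugation-stable set of finite places outside which $\Pi$ is unramified. Assume:

- **(F0)** $S_0$ contains the $p$-adic places, and $\Pi_v$ is Iwahori-spherical for $v\in S_0$. The set $S_1$ is nonempty, and $r_\iota(\Pi)$ is generic there.
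- **(F1)** Every prime that ramifies in $F$ or lies below $S$ splits in an imaginary quadratic subfield of $F$.
- **(F2)** $[F^+_{\bar v}:\mathbb Q_p]<f/4$ for every $\bar v\mid p$.

Choose a large finite extension $E/\mathbb Q_p$, with integers $\mathcal O$ and uniformizer $\varpi$. Realize $r=r_\iota(\Pi)$ over $\mathcal O$, with the eigenvalues of all elements of $r(G_F)$ in $\mathcal O$.

Let $K=\prod K_v$ be hyperspecial outside $S$ and Iwahori at $S_0$. At $S_1$, take it small enough that $K$ is neat and $(\Pi^\infty)^K\neq0$. Let $V$ be the $\mathcal O$-local system on the locally symmetric space $X_K$ given by the weight of $\Pi$.

Let $\mathbb T$ be the restricted tensor product, over $v\nmid p$, of the Bernstein centres of $\mathrm{GL}_m(F_v)$ over $\mathcal O$. For $g\in W_{F_v}$ there is a polynomial $P_{v,g}\in\mathbb T[X]$ that acts on each irreducible characteristic-zero representation as the characteristic polynomial of $g$ in its parameter.

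Let $R_{S'}$ be the universal deformation ring of the determinant [Che] of $\bar r$ on $G_{F,S'}$. We use two facts from [NT, Lemma 2.13 and Proposition 2.14].

- The number of topological generators of $R_{S\cup Q}$ is bounded in terms of $|Q|$.
- For $a\le b$ there is an ideal $I^{[a,b]}\subset R_{S'}$ with the following property. A determinant over a finite local ring kills it exactly when it factors through a Cayley–Hamilton algebra that is *torsion semistable*. This means that, for each $v\mid p$, the algebra is a $G_{F_v}$-subquotient of a lattice in a semistable representation with weights in $[a,b]$.

**Theorem 2.1** (Scholze; Hevesi; A'Campo–Hevesi–Thorne–Whitmore). *After twisting $\Pi$ by a power of the norm, there are integers $a\le b$ and $\kappa\geq1$, an auxiliary prime $\ell$, and a spherical Hecke operator $\eta$ at $\ell$ with $\eta(\Pi)\ne0$, such that the following holds.*

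*Let $K'$ be obtained by shrinking $K$ at a finite set $Q$ of places, prime to $S$ and $\ell$, whose residue characteristics split in an imaginary quadratic subfield of $F$. Let $i\ge1$. Let $\mathbb T(K',i)$ be the image of $\mathbb T$ in $\operatorname{End}H^*(X_{K'},V/\varpi^i)$, localized at the spherical maximal ideal of $\bar r$. Then there are an ideal $J$ with $J^\kappa=0$ and a continuous map $R_{S\cup Q}\to\mathbb T(K',i)/J$ such that:*

- **(T1)** *for $v\nmid p$ and $g\in W_{F_v}$, the characteristic polynomial of $g$ maps to $P_{v,g}$;*
- **(T2)** *the ideal $(\eta I^{[a,b]})^\kappa$ is zero in $\mathbb T(K',i)/J$.*

The map and (T1) are [Hev, Theorem 1.6 and Remark 1.5], with $S_{\rm avoid}$ the set of $p$-adic places. Statement (T2) is a weak paraphrase of the torsion version of the main theorem of [AHTW1], which holds up to bounded $\eta$-torsion. That result is also the input to [AHTW2, §4], where $\eta$ is called $\delta_\ell$. We use it with arbitrary level at $S_1$. The constants do not depend on $K'$ or $i$.

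The twist does not affect any conclusion below.

## 3. Branches of the space of Weil–Deligne representations

Let $k=\overline{\mathbb Q}_p$, let $q>1$ be an integer, and put
$$X_m=\{(\Phi,N)\in \mathrm{GL}_m\times M_m: N\Phi=q\Phi N\}.$$
A pair is generic if no nonzero matrix $h$ satisfies $hN=Nh$ and $\Phi h=qh\Phi$.

The matrix $N$ is nilpotent. The locus where it has a given Jordan type is irreducible of dimension $m^2$ and contains a generic pair. So $X_m$ is equidimensional of dimension $m^2$, and the generic pairs are open and dense.

A *branch* of a complete local ring is a reduced irreducible component $Y$ of its spectrum. We write $TY$ for its tangent space and put
$$\operatorname{ex}(Y)=\dim TY-\dim Y.$$
Products are completed products. Over $k$, the branches of a product are the products of branches (EGA IV, 7.5.7).

For $x=(\Phi,N)\in X_m(k)$, put
$$Z_f(x)=\{([C,\Phi]+C'\Phi,\ [C,N]) : C,C'\in M_m(k),\ [C',N]=0\}.$$
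These are the first-order deformations of $x$ in which the monodromy is conjugate to a constant.

**Proposition 3.1.** *Let $x=(\Phi,N)\in X_n(k)$ and $d\ge2$. Let $Y$ be a branch of $X_{nd}$ at $x^{\oplus d}$ with $\operatorname{ex}(Y)<d^2-n^2-1$.*

1. *We have $TY\supseteq Z_f(x^{\oplus d})$.*
2. *Let $(\Phi',N')\in X_n(k)$ be generic, with $\Phi'$ semisimple and with the same eigenvalues as $\Phi$. Suppose that $\operatorname{rk}N_y^a\ge d\operatorname{rk}N'^a$ for all $a\ge1$, at every point $y\in Y$ where the pair $(\Phi_y,N_y)$ is generic. Then $x$ is generic.*

*Proof.* In characteristic zero, derivations preserve minimal primes. So every branch is stable under infinitesimal conjugation and under infinitesimal scaling of $\Phi$. By Taylor's formula, every branch at $x$ contains the formal line $((1+s)\Phi,N)$.

*Step 1: the tangent space.* The group $\mathrm{GL}_d(k)$ fixes $x^{\oplus d}$ and has no proper subgroup of finite index. It therefore preserves $Y$, and
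$$TY=(U_0\otimes1)\oplus(U\otimes\mathfrak{sl}_d)$$
for subspaces $U_0,U\subset M_n(k)^2$. If $\dim U>n^2$, then
$$\operatorname{ex}(Y)\ge(n^2+1)(d^2-1)-n^2d^2=d^2-n^2-1.$$
Hence $\dim U\le n^2$.

*Step 2: the block-diagonal locus.* The matrix coordinates centred at $x^{\oplus d}$ are eigenvectors for the diagonal torus of $\mathrm{GL}_d$. Choose among them a basis of the cotangent space of $Y$. Exactly $(d^2-d)\dim U$ of the chosen coordinates lie in off-diagonal blocks. Let $J$ be the ideal these generate.

The ring $\mathcal O(Y)/J$ is topologically generated by invariants, so the torus acts trivially on it. Hence all off-diagonal blocks vanish in it. Thus $V(J)$ lies in $X_n^d$, and
$$\dim V(J)\ge n^2d^2-(d^2-d)n^2=n^2d.$$
It follows that $Y\supseteq Y_1\times\dots\times Y_d$ for some branches $Y_j$ at $x$.

The inclusion $TY_j\otimes E_{jj}\subset TY$ gives $TY_j\subset U\cap U_0$. Since $\dim Y_j=n^2$, each $Y_j$ is regular, and $U=TY_j\subset U_0$ has dimension $n^2$.

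Let $B=\mathcal O(Y_1\times\dots\times Y_d)$. It is a power series ring and carries universal pairs $(\Phi_j,N_j)$. Let $\gamma_j:B\to k[[s]]$ be the point given by $((1+s)\Phi,N)$ in the $j$th factor and by $x$ in the others.

*Step 3: the $(1,2)$ block.* Consider the complex
$$M_n(B)\xrightarrow{\partial_0}M_n(B)^2\xrightarrow{\partial_1}M_n(B),$$
$$\partial_0C=(C\Phi_2-\Phi_1C,\ CN_2-N_1C),\qquad \partial_1(a,b)=N_1a+b\Phi_2-q\Phi_1b-qaN_2.$$
Linearize the equations of $Y$ along $\operatorname{Spec}B$ in the direction of the $(1,2)$ block. This gives linear forms on $M_n(B)^2$. Let $\Omega$ be the quotient of the dual module by these forms, and let $\mathcal T=\operatorname{Hom}(\Omega,B)$ be their common kernel.

Then $\Omega\otimes k$ is dual to $U$, so $\Omega$ has $n^2$ generators. Since $Y$ is stable under conjugation and lies in $X_{nd}$,
$$\operatorname{im}\partial_0\subset\mathcal T\subset\ker\partial_1.$$
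The map $C\mapsto C\Phi-(1+s)\Phi C$ is injective over $k[[s]]$. So $\partial_0$ has rank $n^2$ after applying $\gamma_1$, and hence over $B$. Therefore $\Omega$ is free of rank $n^2$, and $\mathcal T$ is a direct summand of rank $n^2$ with reduction $U$.

Let $\mathfrak z\subset M_n(k)$ be the centralizer of $N$. For $C\in\mathfrak z[[s]]$ we have
$$\gamma_1^*\partial_0(C)=\big((C-(1+s)\Phi C\Phi^{-1})\Phi,\ 0\big).$$
The operator $C\mapsto C-(1+s)\Phi C\Phi^{-1}$ is an injective endomorphism of $\mathfrak z[[s]]$. As $\gamma_1^*\mathcal T$ is saturated, it contains $(\mathfrak z\Phi,0)$. Setting $s=0$ gives $Z_f(x)\subset U$. Since $U\subset U_0$ and $Z_f(x^{\oplus d})=Z_f(x)\otimes\mathfrak{gl}_d$, this proves (1).

*Step 4: proof of (2).* Over $\operatorname{Frac}B$, the pair $\bigoplus(\Phi_j,N_j)$ is generic. Indeed, each summand is generic because $Y_j$ dominates a component of $X_n$. The points $\gamma_j$ show that eigenvalues of different $\Phi_j$ never have ratio $q$. So the hypothesis gives
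$$\sum_j\operatorname{rk}N_j^a\ge d\operatorname{rk}N'^a\qquad(a\ge1).\tag{3.1}$$

Grade $\mathcal O(Y_j)^n$ by the residual eigenvalues $\alpha$ of $\Phi_j$. Then $N_j$ sends the $\alpha$-part to the $\alpha/q$-part; call such a map *lowering*. The same holds for $(\Phi',N')$, with the same graded dimensions.

By trace duality, genericity of $(\Phi',N')$ says that every lowering map is $[N',C]$ for a degree-preserving $C$. So the orbit of $N'$ under graded automorphisms is open. Every power of $N'$ therefore has the largest possible rank on every graded piece, and these ranks determine the orbit. By (3.1), each $N_j$ lies in the open orbit over $\operatorname{Frac}B$. It does so wherever a certain nonzero $h_j\in\mathcal O(Y_j)$ is invertible.

At a geometric point where $h_1h_2\neq0$, the map $\partial_1$ is surjective. The elements $\partial_1(C\Phi_2,0)=(N_1C-CN_2)\Phi_2$ give all lowering maps, and $b\mapsto b\Phi_2-q\Phi_1b$ is invertible on all other graded blocks.

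Now $\partial_1$ induces a map $M_n(B)^2/\mathcal T\to M_n(B)$ between free modules of the same rank. Its determinant $D$ is a unit in $B[1/h_1h_2]$. The ring $B$ is factorial, and prime elements of $\mathcal O(Y_j)$ remain prime in it. So $D$ is a unit times $D_1D_2$, with $D_j\in\mathcal O(Y_j)$.

The map $\gamma_1^*\partial_1$ is surjective over $k((s))$, so $\gamma_1(D)\neq0$. But $\gamma_1(D_2)$ is the constant term of $D_2$, so $D_2$ is a unit. Using $\gamma_2$, so is $D_1$.

Thus $\partial_1$ is surjective at the closed point. Its cokernel there is dual to $\{h: hN=Nh,\ \Phi h=qh\Phi\}$, via $h\mapsto\operatorname{tr}(\Phi^{-1}h\,\cdot)$. Hence $x$ is generic. ∎

### Local Galois deformation rings

In the setting of §2.2, let $v\in S$. Let $R_v$ pro-represent the continuous lifts of $r|_{G_{F_v}}$ to Artinian local $E$-algebras, required to be semistable if $v\mid p$. For $v\in S_0$, the Weil–Deligne representation of $r$ is trivial on inertia, so it gives a point $x_v\in X_m$, with $q=q_v$.

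- If $v\in S_1$, then $R_v$ is formally smooth of dimension $m^2$, by genericity.
- If $v\in S_0$ and $v\nmid p$, then $R_v=\widehat{\mathcal O}_{X_m,x_v}$.
- If $v\mid p$, then $R_v$ is equidimensional of dimension $m^2+[F_v:\mathbb Q_p]m(m-1)/2$. After adding $m^2$ variables for a basis of one component of $D_{\rm st}$, it is a power series ring over $\widehat{\mathcal O}_{X_m,x_v}$. See [Kis, 3.2.1, 3.3.1, 3.3.4].

So for $v\in S_0$, the branches of $R_v\widehat\otimes k$ correspond to the branches $Y$ of $X_m$ at $x_v$, with the same value of $\operatorname{ex}$.

**Lemma 3.2.** *If $TY\supseteq Z_f(x_v)$, then every cocycle with class in $H^1_f(F_v,\operatorname{ad}r)$ is tangent to the corresponding branch of $R_v\widehat\otimes k$.*

*Proof.* The cocycle defines a self-extension of $r$. For $v\nmid p$, this splits on inertia. For $v\mid p$, it splits after tensoring with $B_{\rm cris}$, so it is semistable and its $D_{\rm st}$ splits compatibly with $N$. In both cases the induced deformation of $x_v$ lies in $Z_f(x_v)$. ∎

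## 4. Patching

**Proposition 4.1.** *In the setting of §2.2, suppose that $r|_{G_{F_\infty}}$ is absolutely irreducible, and put $l_0=mf-1$. There are branches $Y_v$ of $X_m$ at $x_v$, for $v\in S_0$, with the following properties.*

- **(a)** $\sum_v\operatorname{ex}(Y_v)\le l_0$.
- **(b)** *If $TY_v\supseteq Z_f(x_v)$ for all $v\in S_0$, then $H^1_f(F,\operatorname{ad}r)=0$.*
- **(c)** *If $v\nmid p$ and the pair at $y\in Y_v$ is generic, then $\operatorname{rk}N_y^a\ge\operatorname{rk}N(\Pi_v)^a$ for all $a\geq1$. Here $N(\Pi_v)$ is the monodromy of $\mathrm{rec}^T(\Pi_v)$.*

The proof occupies this section.

### 4.1. Multiplicity one

Let $H=H^*(X_K,V)[1/p]$. By [FS], [JS] and [Clo, Lemme 3.14], the generalized eigenspace of $\Pi$ in $H$ is $H_\infty^*\otimes(\Pi^\infty)^K$, where
$$\dim H_\infty^{q_1-j}=\binom{l_0}{j}$$
for a certain top degree $q_1$.

A generic Iwahori-spherical representation with monodromy of Jordan type $\mu$ is fully induced from twists of Steinberg representations of sizes $\mu_j$. As a module for the finite Hecke algebra, its Iwahori invariants are therefore $\operatorname{Ind}_\mu(\mathrm{sgn})$, induced from the parabolic subalgebra of type $\mu$. This contains $\mathrm{sgn}$ exactly once. Let $e_v$ be the idempotent of $\mathrm{sgn}$.

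Put $S_0'=\{v\in S_0:v\nmid p\}$. Let $\mathcal H$ be the tensor product of the Iwahori–Hecke algebras at $S'_0$, over $E$, and let $e=\prod_{v\in S_0'}e_v$.

We can fix a Hecke operator $t$ that acts on $H$ as an idempotent with
$$tH=H_\infty^*\otimes\bigotimes_{v\in S_0'}\Pi_v^{\mathrm{Iw}}.$$
Take the product of a spherical projector onto the $\Pi$-part, an operator at $S_1$ acting as a rank-one idempotent, and the $e_v$ for $v\mid p$. Then $etH=H^*_\infty$.

### 4.2. Patched complexes

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. "Almost all $i$" and $\lim$ refer to $\mathcal U$. Put $\Gamma=\prod_iG_F$ and $\mathbf T=\prod_i\mathbb T$. For $g\in\Gamma$, put $r^*(g)=\lim r(g_i)$.

A *Taylor–Wiles sequence* $w$ consists of:

- places $w_i$ of degree one with $q_{w_i}\equiv1\pmod{p^i}$;
- Frobenius lifts $\phi_{w,i}\in W_{F_{w_i}}$ that converge in $G_{F,S}$ to an element $\sigma_w$ fixing $F_\infty$;
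- lifts $\tau_{w,i}$ of generators of tame inertia at $w_i$.

These give elements $\phi_w,\tau_w\in\Gamma$. By Chebotarev, $\sigma_w$ can be any element fixing $F_\infty$. We allow $r(\sigma_w)$ to have repeated eigenvalues.

Let $Q$ be a finite set of such sequences, and put $Q_i=\{w_i:w\in Q\}$. We always choose the residue characteristics in $Q_i$ to be distinct, unramified in $F$, and prime to $S$, $\ell$ and the support of $t$.

Let $\Delta_i$ be the maximal $p$-quotient of $\prod_w(k(w_i)^\times)^m$. Obtain $K_i$ from $K$ by taking the kernel of $\prod_w\mathrm{Iw}_{w_i}\to\Delta_i$ at $Q_i$.

Let $\Lambda=\mathcal O[[\mathbb Z_p^{mQ}]]$, with group generators $\delta_{w,j}$ and maximal ideal $\mathfrak m$. The elements $\tau_{w,i}$ and local class field theory give surjections $\Lambda\to\mathcal O[\Delta_i]$ with kernel in $\mathfrak m^i$.

Let $C_i$ be the singular cochain complex of $X_{K_i}$ with coefficients in $V$. It is the complex of $K_i$-invariant cochains on the space at infinite level, with $\mathrm{GL}_m(\mathbb A_F^\infty)$ discrete. So Hecke algebras act on $C_i$ itself.

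The terms of $C_i$ are products of copies of $\mathcal O[\Delta_i]$. By the Borel–Serre compactification, $C_i$ is homotopy equivalent to a complex of finite free $\mathcal O[\Delta_i]$-modules in degrees $[0,\dim X_K]$. The trace identifies coinvariants under a subgroup of $\Delta_i$ with the complex at the corresponding larger level.

Put
$$C_Q=\varprojlim_j\ \prod\nolimits_{\mathcal U}C_i/\mathfrak m^j.$$
By [Pan, Lemma 4.4.3], its terms are $\Lambda$-flat and its formation commutes with quotients of $\Lambda$. The ring $\mathbf T$ acts on $C_Q$. After inverting $p$, so do $\mathcal H$ and $t$.

**Lemma 4.2.** *For each $w\in Q$, the group $\mathbb Z^m\rtimes\mathfrak S_m$ acts on $C_Q$, semilinearly for the permutation of the $\delta_{w,j}$. It commutes with $\mathbf T$ and with the operators at other places. Let $u_{w,j}$ be the standard generators of $\mathbb Z^m$. For $a,b\in\mathbb Z$, the polynomial $(P_{w_i,\phi_{w,i}^a\tau_{w,i}^b})_i$ acts as*
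$$\prod_{j=1}^m(X-u_{w,j}^a\delta_{w,j}^b).$$

*Proof.* The Hecke algebra at $w_i$ is a direct factor of the pro-unipotent Iwahori–Hecke algebra. By [Vig], it has a basis $T_g$ indexed by monomial matrices modulo those in $K_i$. We have $T_gT_h=T_{gh}$ when lengths add, and
$$T_s^2=q_{w_i}T_{s^2}+c_sT_s$$
for suitable lifts $s$ of the simple affine reflections.

Here $c_s$ is a multiple of $1+\gamma+\dots+\gamma^{p^i-1}$ for some $\gamma\in\Delta_i$. This sum is a product of $i$ elements of $\mathfrak m$. Also $q_{w_i}-1\in\mathfrak m^i$. Hence $g\mapsto T_g$ is multiplicative modulo $\mathfrak m^i$. Restrict it to the group generated by the permutation matrices and the diagonal matrices whose entries are powers of the uniformizer corresponding to $\phi_{w,i}$.

The last assertion is the description of $P_{v,g}$ by Bernstein elements [ACC+, Proposition 2.2.7]. Those elements are ratios of the $T_g$ multiplied by powers of $q_{w_i}$. ∎

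Order the eigenvalues of $r(\sigma_w)$ as $\alpha_w=(\alpha_{w,1},\dots,\alpha_{w,m})$, and let $W_w\subset\mathfrak S_m$ be the stabilizer of $\alpha_w$.

In $\Lambda[1/p]$, identify $\delta_{w,j}$ with $\delta_{w,j'}$ whenever $\alpha_{w,j}=\alpha_{w,j'}$, and complete at the augmentation ideal $\mathfrak a$. The result is a power series ring $\mathcal S_Q$ over $E$. It has one variable $\delta_{w,\alpha}-1$ for each $w$ and each distinct eigenvalue $\alpha$ of $r(\sigma_w)$.

Let $\mathcal P_w=E[u_{w,1}^{\pm1},\dots,u_{w,m}^{\pm1}]$, with completion $\widehat{\mathcal P}_w$ at $\alpha_w$. For $\nu\geq 1$, define $D_{Q,\nu}$ by starting from
$$(C_Q\otimes_\Lambda\mathcal S_Q/\mathfrak a^\nu)[t^{-1}]$$
and applying, for each $w$, the exact functor $(-\otimes_{\mathcal P_w}\widehat{\mathcal P}_w)^{W_w}$.

These operations preserve flatness. So $D_{Q,\nu}$ is a complex of free $\mathcal S_Q/\mathfrak a^\nu$-modules, and $D_{Q,\nu+1}/\mathfrak a^\nu=D_{Q,\nu}$.

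**Lemma 4.3.** *For $Q'\subset Q$ there are $\mathbf T$- and $\mathcal H$-equivariant quasi-isomorphisms*
$$D_{Q',\nu}\to D_{Q,\nu}\otimes_{\mathcal S_Q}\mathcal S_{Q'},$$
*compatible in $\nu$. Moreover $H^*(D_{Q,1})=tH$, and $z\in\mathbf T$ acts on it by $\lim z_i(\Pi)$.*

*Proof.* If $Q=\emptyset$, the sequence $C_i$ is constant and homotopy equivalent to a finite free complex. This gives the last assertion in that case. By induction, it suffices to treat $Q=Q'\sqcup\{w\}$.

Form $D'$ like $D_{Q,\nu}\otimes\mathcal S_{Q'}$, but omit the final functor at $w$. It is patched from Iwahori level at $w_i$, and $\mathcal P_w\rtimes\mathfrak S_m$ acts on it.

Consider inclusion and trace between hyperspecial and Iwahori level. One composite is the index, which tends to $m!$. The other is $\sum_{g\in\mathfrak S_m}T_g$. Hence $D_{Q',\nu}=(D')^{\mathfrak S_m}$.

Let $Z=\mathcal P_w^{\mathfrak S_m}$, with completion $\widehat Z$ at $\alpha_w$. Then $\mathcal P_w\otimes_Z\widehat Z$ is the product of the completions of $\mathcal P_w$ along the orbit of $\alpha_w$. Therefore
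$$(D'\otimes_{\mathcal P_w}\widehat{\mathcal P}_w)^{W_w}=(D'\otimes_Z\widehat Z)^{\mathfrak S_m}=D_{Q',\nu}\otimes_Z\widehat Z.$$
By Lemma 4.2 and induction, $Z$ acts on $H^*(D_{Q',1})$ by evaluation at $\alpha_w$. So a power of that maximal ideal kills $H^*(D_{Q',\nu})$. Tensoring with the flat $Z$-module $\widehat Z$ thus leaves the cohomology unchanged. ∎

Over an Artinian local ring, a complex of free modules is the sum of a minimal complex and a contractible one. By Lemma 4.3, the minimal part of $D_{Q,\nu}$ is finite and ends in degree $q_1$. So
$$M_Q=\varprojlim_\nu H^{q_1}(D_{Q,\nu})$$
is finite over $\mathcal S_Q$, with $M_Q/\mathfrak a^\nu=H^{q_1}(D_{Q,\nu})$.

The minimal part of $eD_{Q,\nu}$ has rank $1$ in degree $q_1$ and rank $l_0$ in degree $q_1-1$. Thus $eM_Q\cong\mathcal S_Q/I_Q$, and the image of $I_Q$ in each $\mathcal S_Q/\mathfrak a^\nu$ is generated by $l_0$ elements. By the Artin–Rees lemma,
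$$B_Q:=\operatorname{End}_{\mathcal S_Q}(eM_Q)=\mathcal S_Q/I_Q,\qquad I_Q\text{ is generated by }l_0\text{ elements}.\tag{4.1}$$
In particular, every branch of $B_Q$ has dimension at least $\dim\mathcal S_Q-l_0$.

The rings $\mathbf T$ and $\widehat{\mathcal P}_w^{W_w}$ map to $B_Q$. Lemma 4.3 gives surjections $B_Q\to B_{Q'}$ compatible with $\mathbf T$.

Finally, $M_Q/\mathfrak a$ is an irreducible $\mathcal H$-module, so $M_Q=\mathcal HeM_Q$ by Nakayama's lemma. Hence $\mathcal S_Q$ and $\mathbf T$ act on all of $M_Q$ through $B_Q$.

### 4.3. Galois representations

**Lemma 4.4.** *Let $A$ be a quotient of $B_Q$ that is a domain. There is a lift $r_A:\Gamma\to\mathrm{GL}_m(A)$ of $r^*$ with the following properties.*

1. *The characteristic polynomial of $r_A(g)$ depends only on the images of the $g_i$ in certain finite quotients of the groups $G_{F,S\cup Q_i}$. If $g_i\in W_{F_{v_i}}$ with $v_i\nmid p$, it is the image of $(P_{v_i,g_i})_i$.*
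2. *For each Artinian quotient $A'$ of $A$, the group $r_{A'}(\Gamma)$ lies in a finite $\mathcal O$-subalgebra $\mathcal L\subset M_m(A')$. For each $j$ and almost all $i$, there is a continuous homomorphism $r_i:G_{F,S\cup Q_i}\to(\mathcal L/\varpi^j)^\times$, and $r_{A'}(g)\equiv\lim r_i(g_i)$.*
3. *For $v\in S$, the restriction of $r_{A'}$ to the diagonal copy of $G_{F_v}$ is continuous. It is semistable if $v\mid p$.*
4. *If $w\in Q$ and $r_A(\phi_w)$ has nonzero discriminant, then*
$$r_A(\tau_w)=\sum_\alpha\delta_{w,\alpha}\,\mathrm{pr}_{w,\alpha}.$$
*Here $\mathrm{pr}_{w,\alpha}$ projects onto the summand of $A^m$ on which $\phi_w$ has residual eigenvalue $\alpha$.*

*Proof.* Write $R_i=R_{S\cup Q_i}$, and let $R_i\to\mathbb T_i=\mathbb T(K_i,i)/J$ be the map of Theorem 2.1.

*Construction and (1).* We claim that $\mathbf T\to A$ factors through $\prod\mathbb T_i$. Let $z\in\mathbf T$ map to zero in that product. Choose spherical operators $z_i'$ that are $1$ modulo the maximal ideal of $\bar r$ and act as the idempotent of the localization.

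Then $z_i'z_i^\kappa$ kills $H^*(C_i/\varpi^i)$. Its $(\dim X_K+1)$st power is therefore zero in the derived category of $(\mathcal O/\varpi^i)[\Delta_i]$, hence null-homotopic. The homotopies patch, so $z'z^\kappa$ is nilpotent on $M_Q$. As $z'$ is a unit in the domain $A$, the claim follows.

We obtain a map $\theta:\prod R_i\to A$. It kills $\prod_i I^{[a,b]}$, by (T2) and because $\eta$ is a unit in $A$. Modulo $\mathfrak m_A$ it is $(y_i)\mapsto\lim y_i(r)$, because the coefficients of Frobenius polynomials generate a dense subring of $R_i$.

The universal traces give a pseudocharacter $\Gamma\to A$ lifting $\operatorname{tr}r^*$. Since $r^*$ is absolutely irreducible, this is the trace of a lift $r_A$ (Nyssen, Rouquier; see [Che, Theorem 2.22]). Part (1) follows from (T1) and the finiteness of $\mathbb T_i$.

*Proof of (2).* Choose surjections $\mathcal O[[X_1,\dots,X_{g_0}]]\to R_i$, with $g_0$ independent of $i$, such that the variables vanish at $r$. Then each $\theta(X_a)$ is nilpotent in $A'$.

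The ideal of sequences in $\prod\mathcal O$ with limit zero equals its own square and maps into $\mathfrak m_A$. So $\theta$ kills it. Truncating power series now shows that
$$\theta((h_i)_i)=(\lim h_i)(\theta X_1,\dots,\theta X_{g_0})\quad\text{in }A',$$
for any sequence of power series $h_i$. Hence the image $A^\circ$ of $\theta$ in $A'$ is finite over $\mathcal O$.

For any $j'$, the evaluation map $\mathcal O[[X]]\to A^\circ/\varpi^{j'}$ factors through a map $\theta_i:R_i\to A^\circ/\varpi^{j'}$ killing $I^{[a,b]}$, for almost all $i$. Otherwise we could choose a counterexample for almost every $i$. Since the target is finite, the resulting sequence would have nonzero image under $\theta$, a contradiction. This is Łoś's principle, which we use repeatedly.

Choose $\gamma_1,\dots,\gamma_{m^2}\in G_F$ whose images form a basis of $M_m(E)$. Let $\gamma_a^*\in M_m(A')$ be the basis dual to the $r_{A'}(\gamma_a)$ under the trace. Then
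$$r_{A'}(g)=\sum_a\operatorname{tr}r_{A'}(g\gamma_a)\,\gamma_a^*.$$
So $\mathcal L=A^\circ[r_{A'}(\Gamma)]$ lies in the finite $\mathcal O$-module $\mathcal L^*=\sum A^\circ\gamma_a^*$. Inverting the Gram matrix over $A^\circ[1/p]$ gives an integer $c$ with $\varpi^c\mathcal L^*\subset\mathcal L$. Take $j'=j+c$ and define
$$r_i(g)=\sum_a\theta_i(\operatorname{tr}(g\gamma_a))\,\gamma_a^*\in\mathcal L^*/\varpi^j\mathcal L.\tag{4.2}$$
These are continuous functions with values in a finite set, and $\lim r_i(g_i)\equiv r_{A'}(g)$. By Łoś's principle, for almost all $i$ they are homomorphisms to $(\mathcal L/\varpi^j)^\times$ whose images span $\mathcal L/\varpi^j$ over $A^\circ$.

*Proof of (3).* The group $G_{F_v}$ is topologically finitely generated. So for almost all $i$, the restriction $r_i|_{G_{F_v}}$ is independent of $i$ and equals $r_{A'}\bmod\varpi^j$. This gives continuity.

The determinant of $\theta_i$ factors through a torsion semistable Cayley–Hamilton algebra. By (4.2), an element of the group ring that vanishes in this algebra also vanishes in $\mathcal L/\varpi^j$. So $\mathcal L/\varpi^j$ is a subquotient of that algebra, and is torsion semistable with weights in $[a,b]$.

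This holds for all $j$, so $\mathcal L[1/p]$ is semistable by the main theorem of [Liu]. Hence so is $M_m(A')$, which is a quotient of a finite sum of copies of $\mathcal L[1/p]$.

*Proof of (4).* The representation $r^*$ is trivial on $\prod I_{F_{w_i}}$. So for almost all $i$, the group $r_i(I_{F_{w_i}})$ consists of unipotent elements and is a $p$-group. It is thus generated by $r_i(\tau_{w,i})$. As $q_{w_i}\to1$, it follows that $r_A(\phi_w)$ and $r_A(\tau_w)$ commute.

Let $\chi_\alpha\in A[X]$ be the image of $\prod_{\alpha_{w,j}=\alpha}(X-u_{w,j})$. Modulo $\mathfrak m_A$ it is a power of $X-\alpha$. By (1), Lemma 4.2 and linear independence of characters of $\mathbb Z^2$, the joint eigenvalues of $(\phi_w,\tau_w)$ are the pairs $(u,\delta_{w,\alpha})$ with $\chi_\alpha(u)=0$.

If $r_A(\phi_w)$ has distinct eigenvalues, then $r_A(\tau_w)$ is semisimple over $\operatorname{Frac}A$. The formula follows. ∎

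### 4.4. The choice of $Q$

For $\sigma\in G_{F_\infty}$, let $\mathrm{pr}_{\sigma,\alpha}$ be the projector onto the generalized $\alpha$-eigenspace of $r(\sigma)$. Fix a basis of $\mathbb Z_p(1)$. Then
$$\lambda_{\sigma,\alpha}(y)=\operatorname{tr}\big(\mathrm{pr}_{\sigma,\alpha}\,y(\sigma)\big)$$
is a well-defined linear form on $H^1(G_{F,S},\operatorname{ad}r(1))$.

**Lemma 4.5.** *The forms $\lambda_{\sigma,\alpha}$ have zero common kernel. Also, $r(\sigma_0)$ has distinct eigenvalues for some $\sigma_0\in G_{F_\infty}$.*

*Proof.* First, $H^0(F',\operatorname{ad}r(1))=0$ for every finite Galois extension $F'/F$. Otherwise, by Clifford theory, some constituent $r'$ of $r|_{G_{F'}}$ satisfies $r'^\gamma\cong r'(1)$ with $\gamma\in\operatorname{Gal}(F'/F)$. Iterating gives $r'\cong r'(a)$ for some $a>0$, which is impossible on determinants.

Let $L/F$ be cut out by $r$ and the cyclotomic character. The Lie algebra of $\operatorname{Gal}(L/F)$ is reductive, and it acts on $\operatorname{ad}r(1)$ semisimply and without invariants. So its cohomology with these coefficients vanishes. By Lazard's comparison theorem, $H^1(L/F,\operatorname{ad}r(1))=0$.

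Thus, if $y\ne0$, the span $U$ of $y(G_L)$ is nonzero. Let $\mathbf H$ be the Zariski closure of $r(G_{F_\infty})$. By Burnside's theorem, $\operatorname{tr}(hU)\ne0$ for $h$ in a nonempty open subset of $\mathbf H$.

The group $\mathbf H$ is reductive. Its semisimple elements form a constructible set, which is dense because over $\mathbb C$ it contains a maximal compact subgroup. So there is $\sigma\in G_{F_\infty}$ with $r(\sigma)$ semisimple and $\operatorname{tr}(r(\sigma)U)\ne0$.

Hence $\operatorname{tr}(\mathrm{pr}_{\sigma,\alpha}y(g))\ne0$ for some $\alpha$ and some $g\in G_L$. Since $y(g\sigma)=y(g)+y(\sigma)$, one of $\lambda_{\sigma,\alpha}(y)$ and $\lambda_{g\sigma,\alpha}(y)$ is nonzero.

For the last assertion, let $\mathbf G$ be the Zariski closure of $r(G_F)$. The quotient $\mathbf G/\mathbf H$ is commutative. So a $\mathbf G$-stable complement to $\operatorname{Lie}\mathbf H$ in $\operatorname{Lie}\mathbf G$ commutes with $\mathbf G$, and consists of scalars. By Sen's theorem, $\operatorname{Lie}\mathbf G\otimes\mathbb C_p$ contains an element with distinct eigenvalues. The same is then true of $\operatorname{Lie}\mathbf H\otimes\mathbb C_p$, of $\mathbf H$, and of its dense subgroup $r(G_{F_\infty})$. ∎

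**Lemma 4.6.** *There are a set $Q$ and a branch $\operatorname{Spec}A$ of $B_Q$ such that the forms $\lambda_{\sigma_w,\alpha}$, for $w\in Q$, have zero common kernel, and every $r_A(\phi_w)$ has nonzero discriminant.*

*Proof.* Let $Q'$ consist of $l_0+1$ sequences with $\sigma_w=\sigma_0$. Let $\operatorname{Spec}A_1$ be a branch of $B_{Q'}$.

Suppose that for each $w\in Q'$ the elements $\delta_{w,1},\dots,\delta_{w,m}$ satisfy a nontrivial multiplicative relation in $A_1$. These relations have independent differentials, so $\dim A_1\le\dim\mathcal S_{Q'}-l_0-1$. This contradicts (4.1).

So for some $w_0\in Q'$, the eigenvalues of $r_{A_1}(\tau_{w_0})$ are multiplicatively independent. The powers of this matrix are then Zariski dense in a maximal torus of $\mathrm{GL}_m$ over $\operatorname{Frac}A_1$.

For any invertible matrix $g$, the polynomial $\det(X-g\operatorname{diag}(z_1,\dots,z_m))$ is separable in $X$; this fact is due to Choi, Huang, Li and Sze. Indeed, it has degree at most one in each $z_j$, so a repeated monic irreducible factor is independent of $z$. Setting $z=0$ shows that this factor is $X$, which contradicts $\det g\neq0$.

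Choose finitely many $\sigma_b\in G_{F_\infty}$ whose forms have zero common kernel. By the above, there are integers $a_b$ such that $r_{A_1}(\sigma_b\tau_{w_0}^{a_b})$ has nonzero discriminant.

Use Chebotarev to choose a sequence $w_b$ such that $\phi_{w_b,i}$ agrees with $\sigma_b\tau_{w_0,i}^{a_b}$ in a sufficiently large finite quotient of $G_{F,S\cup Q'_i}$. Since $\tau_{w_0,i}$ is trivial in $G_{F,S}$, we can arrange that $\sigma_{w_b}=\sigma_b$. By Lemma 4.4(1), we can also arrange that $r_{A_1}(\phi_{w_b})$ has nonzero discriminant.

Let $Q=Q'\cup\{w_b\}_b$. Choose a branch $\operatorname{Spec}A$ of $B_Q$ containing $\operatorname{Spec}A_1$. By Lemma 4.4(1), the discriminant of each $r_A(\phi_w)$ is the image of an element of $\mathbf T$ that is nonzero in $A_1$. ∎

### 4.5. Proof of Proposition 4.1(a) and (b)

Fix $Q$ and $A$ as in Lemma 4.6. Put
$$s=\dim\mathcal S_Q,\qquad h=\dim H^1(G_{F,S},\operatorname{ad}r(1)),\qquad h^0_S=\sum_{v\in S}\dim H^0(F_v,\operatorname{ad}r).$$
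Let $\mathrm{Sha}$ be the kernel of the localization map
$$\mathrm{loc}:H^1(G_{F,S},\operatorname{ad}r)\to\bigoplus_{v\in S}H^1(F_v,\operatorname{ad}r).$$
There are $f$ complex places, so the Greenberg–Wiles formula gives
$$\dim\mathrm{Sha}-h=1-m^2f-h^0_S.\tag{4.3}$$

Let $TA$ be the tangent space of $A$, viewed as a space of derivations $A\to E$. By (4.1), an element $\xi\in TA$ is determined by the $s$ numbers $\xi(\delta_{w,\alpha})$.

Each $\xi$ gives a lift $(1+\varepsilon c_\xi)r^*$, and hence local classes $\mathrm{loc}(\xi)$ at $S$. By Lemma 4.4(4),
$$c_\xi(\tau_w)=\sum_\alpha\xi(\delta_{w,\alpha})\,\mathrm{pr}_{\sigma_w,\alpha}.$$

We claim that there are units $\beta_w\in\mathbb Z_p^\times$ such that, for all $\xi$ and all $y\in H^1(G_{F,S},\operatorname{ad}r(1))$,
$$\sum_{v\in S}\langle\mathrm{loc}_v\xi,y\rangle_v+\sum_{w,\alpha}\beta_w\,\xi(\delta_{w,\alpha})\,\lambda_{\sigma_w,\alpha}(y)=0.\tag{4.4}$$
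Scale $\xi$ and $y$ so that everything is integral. By Lemma 4.4(2), $c_\xi\bmod\varpi^j$ is the limit of continuous cocycles $c_i$ on $G_{F,S\cup Q_i}$. The local invariants of $\operatorname{tr}(c_i\cup y)$ sum to zero.

Since $y$ is unramified at $w_i$, the invariant there is $\beta_{w,i}\operatorname{tr}(c_i(\tau_{w,i})\,y(\phi_{w,i}))$, where the unit $\beta_{w,i}$ depends only on $\tau_{w,i}$. Taking the limit in $i$, and then letting $j\to\infty$, gives (4.4).

Let $T_0\subset TA$ be the kernel of $\mathrm{loc}$. Let $T_1\supset T_0$ be the space of $\xi$ such that $\mathrm{loc}(\xi)$ comes from $H^1(G_{F,S},\operatorname{ad}r)$. For $\xi\in T_1$, the first sum in (4.4) vanishes by global reciprocity. By Lemma 4.6, the second sum then imposes $h$ independent conditions on the numbers $\xi(\delta_{w,\alpha})$. Hence
$$\dim T_0\le\dim T_1\le s-h.\tag{4.5}$$

Let $A^\square$ be a power series ring over $A$ in $m^2|S|$ framing variables, and put $R^{\rm loc}=\widehat\bigotimes_{v\in S}R_v$. Lemma 4.4(3) gives a map $R^{\rm loc}\to A^\square$. Its relative tangent space has dimension $g_1=\dim T_0+h_S^0$. So it extends to a surjection
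$$R^{\rm loc}[[X_1,\dots,X_{g_1}]]\twoheadrightarrow A^\square.\tag{4.6}$$
We have $\dim R^{\rm loc}=m^2|S|+m(m-1)f$. Comparing dimensions and using (4.1) gives
$$s-mf+1\le\dim A\le m(m-1)f+\dim T_0+h^0_S.$$
By (4.3), this says that $\dim T_0\ge s-h+\dim\mathrm{Sha}$. Together with (4.5), it follows that
$$\mathrm{Sha}=0,\qquad T_0=T_1,$$
and that the two sides of (4.6) have the same dimension.

Let $\widetilde Y$ be a branch of $A^\square\widehat\otimes k$ of maximal dimension. It is also a branch of the source of (4.6) over $k$. So it is the product of a formally smooth factor and branches of the rings $R_v\widehat\otimes k$ for $v\in S_0$. Let $Y_v$ be the corresponding branches of $X_m$. Then
$$\sum_v\operatorname{ex}(Y_v)=\operatorname{ex}(\widetilde Y)\le\dim TA-\dim A\le s-(s-l_0)=l_0.$$
This proves (a).

Under the hypothesis of (b), Lemma 3.2 shows that $\mathrm{loc}(TA)$ contains $\bigoplus_{v\in S}H^1_f(F_v,\operatorname{ad}r)$. Given $c\in H^1_f(F,\operatorname{ad}r)$, choose $\xi$ with $\mathrm{loc}(\xi)=\mathrm{loc}(c)$. Then $\xi\in T_1=T_0$, so $c\in\mathrm{Sha}=0$. This proves (b).

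### 4.6. Proof of Proposition 4.1(c)

Let $v\nmid p$ and $y\in Y_v$ be as in (c). Let $k_y$ be an algebraic closure of the residue field at $y$; it is abstractly isomorphic to $\mathbb C$. As $Y_v$ is a factor of $\widetilde Y$, there is a map $A\to k_y$ under which $r_A(\mathrm{Frob}_v)$ becomes conjugate to $\Phi_y$.

Consider $M_y=M_Q\otimes_{B_Q}k_y$ as a module over the Iwahori–Hecke algebra at $v$. Since $eM_y\ne0$, it has an irreducible constituent $\pi_y^{\rm Iw}$ containing $\mathrm{sgn}$.

The representation $\pi_y$ is generic. Indeed, it is a constituent of an unramified principal series. That series contains $\mathrm{sgn}$ exactly once, and its generic constituent contains $\mathrm{sgn}$.

By Lemma 4.4(1), the parameter of $\pi_y$ has the same Frobenius eigenvalues as $\Phi_y$. Both that parameter and $(\Phi_y,N_y)$ are generic, so their monodromy operators have the same Jordan type $\mu'$.

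Let $\mu$ be the Jordan type of $N(\Pi_v)$. The finite Hecke algebra is semisimple. By Nakayama's lemma, each of its irreducible modules that occurs in $M_y$ also occurs in $M_Q/\mathfrak a$, and hence in $\Pi_v^{\rm Iw}$.

So every constituent of $\operatorname{Ind}_{\mu'}(\mathrm{sgn})$ occurs in $\operatorname{Ind}_\mu(\mathrm{sgn})$. By Young's rule, $\mu'$ dominates $\mu$. This is equivalent to the rank inequalities in (c). ∎

## 5. Proofs of the theorems

**Proposition 5.1.** *If $\rho|_{G_{F_\infty}}$ is irreducible, then $H^1_f(F,\operatorname{ad}\rho)=0$, and $\rho$ is generic at every $v\nmid p$.*

*Proof.* *Step 1: base change.* Both conclusions descend from any finite extension of $F$.

The image of the sum of $\rho$ and the cyclotomic character is a compact $p$-adic Lie group, so its Frattini subgroup is open. Hence any extension linearly disjoint from a certain finite extension preserves this image. It then preserves the irreducibility hypothesis and, if it is solvable, the cuspidality of the base change of $\pi$ [AC]. We choose each extension below in this way.

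Let $\Sigma$ consist of $p$ and the primes below the ramified places of $\pi$. We make three extensions in turn.

1. Make a solvable CM extension over which $\pi$ is everywhere Iwahori-spherical [CHT, Lemma 4.1.2].
2. Adjoin an imaginary quadratic field $F_0$ in which every prime of $\Sigma$ is inert. Also adjoin a cyclic quintic field in which $p$ splits; this ensures (F2).
3. Adjoin $\sqrt{-l_1},\sqrt{-l_2},\sqrt{-l_3}$ for large primes $l_j\equiv3\pmod 4$. Choose $l_1$ so that the primes of $\Sigma$, and those ramified so far, split in $\mathbb Q(\sqrt{-l_1})$. Then take $l_2\equiv-1\pmod{l_1}$, $l_3\equiv-1\pmod{l_2}$ and $l_3\equiv1\pmod{l_1}$.

Now every prime that lies in $\Sigma$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$. From here on, $F$ and $f=[F^+:\mathbb Q]$ are fixed. Let $S_0$ be the set of places above $\Sigma$.

*Step 2: an auxiliary character.* Choose an odd prime $d$ with
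$$d^2>n^2+ndf.\tag{5.1}$$
Choose a prime $l\notin\Sigma$ that splits completely in $F(\zeta_d,\ a^{1/d}:a\in\Sigma)$. Let $M\subset\mathbb Q(\zeta_l)$ be the subfield of degree $d$. It is totally real, and the primes of $\Sigma$ split in it.

Put $L_0=F_0M$ and $L=FM$. Then $L/F$ is cyclic of degree $d$, split at $S_0$, and totally ramified above $l$. Every prime of $L_0$ above $\Sigma$ is fixed by complex conjugation $c$.

Let $\tau_1,\dots,\tau_d$ be the embeddings of $L_0$ that extend a fixed embedding of $F_0$. Let $b$ be a large multiple of the number of roots of unity in $L_0$. For a unit $u$, the ratio $u/\bar u$ is a root of unity. So
$$(\alpha)\longmapsto\prod_{j=1}^d\tau_j(\alpha/\bar\alpha)^{jb}$$
is well defined on principal ideals. Extend it to an everywhere unramified algebraic Hecke character $\psi_0$, and put
$$\psi=(\psi_0/\psi_0^c)\circ N_{L/L_0}.$$
Then $\psi_w=1$ for every place $w$ above $S_0$, including the $p$-adic places. At the $d$ embeddings of $L$ above a given embedding of $F$, the Hodge–Tate weights of $\psi$ are $2b,4b,\dots,2db$, or their negatives.

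*Step 3: the tensor product.* Let $r=\rho\otimes\operatorname{Ind}_L^F\psi$, of dimension $m=nd$. For large $b$, its Hodge–Tate weights are distinct at each embedding.

We check that $r|_{G_{F_\infty}}$ is irreducible. The extension $L/F$ is totally ramified above $l$, where $\rho$ and $F_\infty/F$ are unramified. So $[LF_\infty:F_\infty]=d$, and $\rho$ is irreducible over $LF_\infty$.

Suppose that $\rho\psi\cong\rho\psi^\gamma$ over $LF_\infty$ for some $1\ne\gamma\in\operatorname{Gal}(L/F)$. Then $(\psi/\psi^\gamma)^n$ factors through the cyclotomic character, so it has the same weight at every embedding. But its weights at conjugate embeddings are opposite and nonzero. Mackey's criterion now gives irreducibility.

By [AC, Hen], the representation
$$\Pi=\mathrm{AI}_L^F(\pi_L\otimes\psi)\otimes|\det|^{(m-n)/2}$$
is cuspidal and regular algebraic, with $r_\iota(\Pi)=r$. For $v\in S_0$ we have
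$$\mathrm{WD}(r|_{G_{F_v}})=\mathrm{WD}(\rho|_{G_{F_v}})^{\oplus d},\qquad \mathrm{rec}^T(\Pi_v)=\mathrm{rec}^T(\pi_v)^{\oplus d}.$$
Let $S_1$ be the set of places above $l$. There the parameter of $\Pi$ has zero monodromy, so $r$ is generic by §2.1. Thus (F0)–(F2) hold.

*Step 4: conclusion.* Proposition 4.1(a) and (5.1) give, for every $v\in S_0$,
$$\operatorname{ex}(Y_v)\le ndf-1<d^2-n^2-1.$$
By Propositions 3.1(1) and 4.1(b), $H^1_f(F,\operatorname{ad}r)=0$. Since $\operatorname{ad}\rho$ is a direct summand of $\operatorname{ad}r$, we get $H^1_f(F,\operatorname{ad}\rho)=0$.

For $v\in S_0$ with $v\nmid p$, Proposition 4.1(c) verifies the hypothesis of Proposition 3.1(2), with $(\Phi',N')=\mathrm{rec}^T(\pi_v)$. So $\rho$ is generic at $v$. At the places outside $S_0$, $\pi$ is unramified, and §2.1 applies. ∎

**Proof of Theorem A.** The first assertion is part of Proposition 5.1. If $\rho$ is also generic above $p$, then it is generic everywhere, and $H^1_g=H^1_f$ by §2.1. ∎

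**Proof of Theorem B.** After a quadratic base change that is split at $v$ and preserves irreducibility, we may assume that $F$ is imaginary. We induct on $n$. If $\rho|_{G_{F_\infty}}$ is irreducible, we apply Proposition 5.1 and §2.1.

Otherwise, $\operatorname{End}_{G_{F_\infty}}(\rho)$ contains a nontrivial character $\chi$ of $\operatorname{Gal}(F_\infty/F)$. Then $\rho\cong\rho\otimes\chi$, so $\chi^n=1$. Replacing $\chi$ by a power, we may assume that it has prime order. It cuts out a CM field $F'\subset F_\infty$, and $\pi\cong\pi\otimes\chi$ by strong multiplicity one.

By [AC], up to a twist by a power of the norm, $\pi$ is automorphically induced from a regular algebraic cuspidal $\pi'$ of smaller rank over $F'$. Moreover $\rho=\operatorname{Ind}r_\iota(\pi')$, so $r_\iota(\pi')$ is irreducible. By induction, $\pi'$ satisfies (LG$_w$) for all $w\mid v$. Automorphic induction is compatible with the local Langlands correspondence at every place [Hen], so (LG$_v$) holds for $\pi$. ∎

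**Proof of Corollary C.** If $n=2$ and $\rho$ were reducible, it would be a sum of two de Rham characters. These come from Hecke characters, which contradicts the cuspidality of $\pi$ by [JS]. For $n=3$ and $F$ totally real, irreducibility is proved in [BH]. So Theorem B applies in both cases.

As in the last proof, reducibility over $F_\infty$ forces $\pi\cong\pi\otimes\chi$ for a nontrivial finite order character $\chi$ of $\operatorname{Gal}(F_\infty/F)$. If there is no such $\chi$, Theorem A applies. ∎

## References

- [A] L. A'Campo, *Rigidity of automorphic Galois representations over CM fields*, IMRN (2024), 4541–4623.
- [AC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Princeton, 1989.
- [ACC+] P. Allen et al., *Potential automorphy over CM fields*, Ann. of Math. 197 (2023).
- [AHTW1] L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, *Local-global compatibility of automorphic Galois representations over CM fields at p*, arXiv:2607.11763.
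- [AHTW2] L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, *Adjoint Bloch–Kato Selmer groups of regular algebraic automorphic Galois representations*, arXiv:2607.11769.
- [All] P. Allen, *Deformations of polarized automorphic Galois representations and adjoint Selmer groups*, Duke Math. J. 165 (2016).
- [AN] P. Allen, J. Newton, *Monodromy for some rank two Galois representations over CM fields*, Doc. Math. 25 (2020).
- [BH] G. Böckle, C.-Y. Hui, *Weak abelian direct summands and irreducibility of Galois representations*, arXiv:2404.08954.
- [Car] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012); *Monodromy and local-global compatibility for l = p*, Algebra Number Theory 8 (2014).
- [Che] G. Chenevier, *The p-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, in Automorphic Forms and Galois Representations I, 2014.
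- [CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. Math. IHÉS 108 (2008).
- [Clo] L. Clozel, *Motifs et formes automorphes*, in Automorphic Forms, Shimura Varieties, and L-functions I, 1990.
- [FS] J. Franke, J. Schwermer, *A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups*, Math. Ann. 311 (1998).
- [Hen] G. Henniart, *Induction automorphe globale pour les corps de nombres*, Bull. Soc. Math. France 140 (2012).
- [Hev] B. Hevesi, *Local-global compatibility at p ≠ ℓ for torsion automorphic forms*, arXiv:2606.31698.
- [HLTT] M. Harris, K.-W. Lan, R. Taylor, J. Thorne, *On the rigid cohomology of certain Shimura varieties*, Res. Math. Sci. 3 (2016).
- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic forms II*, Amer. J. Math. 103 (1981).
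- [Kis] M. Kisin, *Potentially semi-stable deformation rings*, J. Amer. Math. Soc. 21 (2008).
- [Liu] T. Liu, *Torsion p-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. ÉNS 40 (2007).
- [Mat] K. Matsumoto, *On the potential automorphy and the local-global compatibility for the monodromy operators at p ≠ l over CM fields*, arXiv:2312.01551.
- [NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).
- [Pan] L. Pan, *The Fontaine–Mazur conjecture in the residually reducible case*, J. Amer. Math. Soc. 35 (2022).
- [Sch] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).
- [Tho] J. Thorne, *On the vanishing of adjoint Bloch–Kato Selmer groups of irreducible automorphic Galois representations*, arXiv:2207.04925.
- [Var] I. Varma, *Local-global compatibility for regular algebraic cuspidal automorphic representations when ℓ ≠ p*, Forum Math. Sigma 12 (2024).
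- [Vig] M.-F. Vignéras, *The pro-p-Iwahori Hecke algebra of a reductive p-adic group I*, Compos. Math. 152 (2016).
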